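\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.5cm]{geometry}
\usepackage{hyperref}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{c_{\mathrm{Gr}}}
\newcommand{\cst}{c_{\mathrm{Gr}}^{\mathrm{st}}}
\newcommand{\cHZ}{c_{\mathrm{HZ}}}
\newcommand{\cEHZ}{c_{\mathrm{EHZ}}}

\title{Characterizing symplectic capacities by stabilization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The strong Viterbo conjecture fails because the Gromov width of a convex body can be smaller than the minimal action of a closed characteristic on its boundary. We show that this gap disappears after stabilization. For every exact symplectic manifold $M$, the Gromov width of $M\times\C^N$ is, in the limit $N\to\infty$, at least the Hofer--Zehnder capacity of $M$. For a convex body the limit is exactly the minimal action. We deduce that all ball normalized capacities which are unchanged by taking the product with $\C$ coincide on convex bodies, in every dimension. The construction of the balls is elementary, so it also shows that Gromov's non-squeezing theorem implies the Weinstein conjecture in $\R^{2n}$.
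\end{abstract}

\section{Introduction}

There are two classical ways to measure the size of a symplectic manifold. Gromov \cite{gromov} asked how large a ball it contains. Ekeland, Hofer and Zehnder \cite{EH,HZ90} asked how large a Hamiltonian on it can be before short periodic orbits appear. Both answers are instances of one notion. We equip $\R^{2n}=\C^n$ with the form $\omega=\sum dx_i\wedge dy_i$, and we write $X\hookrightarrow X'$ if a symplectic embedding defined near $X$ maps $X$ into $X'$. A \textbf{symplectic capacity} associates a number $c(X)\in[0,\infty]$ with every $X\subset\R^{2n}$, for every $n\ge1$, subject to two conditions:
\begin{description}
\item{(Monotonicity)} $c(X)\le c(X')$ whenever $X,X'\subset\R^{2n}$ and $X\hookrightarrow X'$.
\item{(Conformality)} $c(rX)=r^2c(X)$ for all $r>0$.
\end{description}
Let $B^{2n}(a)=\{z\in\C^n\mid \pi|z|^2\le a\}$ and $Z^{2n}(a)=B^2(a)\times\C^{n-1}$. A capacity is \textbf{ball normalized} if $c(B^{2n}(1))=c(Z^{2n}(1))=1$ for all $n$. The smallest one is the Gromov width
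\[
\cG(X)=\sup\{a\mid B^{2n}(a)\hookrightarrow X\}.
\]

A \textbf{convex body} is a compact convex set with non-empty interior. On a smooth convex body $K$, the Ekeland--Hofer and Hofer--Zehnder capacities both equal the minimal action of a closed characteristic of $\partial K$. This number, extended by continuity to all convex bodies, is denoted by $\cEHZ(K)$. The strong Viterbo conjecture predicted that every ball normalized capacity takes this value on $K$. The prediction holds for monotone toric domains \cite{GHR,CGH} and in a $C^2$-neighborhood of the ball \cite{Edt,ABE}, and it has recently been established for products of a symmetric convex body with its polar \cite{OAI}. In general it is false.

\begin{theorem}[Haim-Kislev and Ostrover \cite{HO}]\label{thm:HO}
There is a convex body $K_0\subset\R^4$ with $\cEHZ(K_0)=1$ and $\operatorname{vol}(K_0)<1/2$. In particular, $\cG(K_0)<\cEHZ(K_0)$.
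\end{theorem}

Gutt and Ramos \cite{GR} asked whether some symplectic capacities can be characterized axiomatically. They tested the axiom which prescribes the values on all ellipsoids, and found that it can fail to determine a capacity even on a polydisk. In view of Theorem \ref{thm:HO}, the basic case of their question is the following.

\begin{question}\label{q:main}
Is there a natural axiom which, added to the ball normalization, determines a capacity on all convex bodies?
\end{question}

We answer it with an axiom that relates different dimensions.

\begin{defn}
A symplectic capacity $c$ is \textbf{stable} if $c(X\times\C)=c(X)$ for every $X$. The \textbf{stable Gromov width} of a subset of $\R^{2n}$, or of a symplectic manifold, is
\[
\cst(X)=\lim_{N\to\infty}\cG(X\times\C^N).
\]
\end{defn}

The sequence is non-decreasing because $B^{2k+2}(a)\subset B^{2k}(a)\times\C$. By the non-squeezing theorem \cite{gromov}, $\cst$ is a stable ball normalized capacity. Every other such capacity $c$ satisfies $c(X)=c(X\times\C^N)\ge\cG(X\times\C^N)$, and so
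\begin{equation}\label{eq:smallest}
c\ge\cst.
\end{equation}
Stability has recently been proved for the capacities of open sets defined by microlocal sheaves, see \cite{LZ}.

To state our results we recall the Hofer--Zehnder capacity of a symplectic manifold $M$ without boundary. We call a periodic orbit \textbf{fast} if it is non-constant and has period at most $1$. Then $\cHZ(M)$ is the supremum of $\max H$ over all compactly supported smooth functions $H:M\to[0,\infty)$ which take each of the values $0$ and $\max H$ on a non-empty open set and whose Hamiltonian flow has no fast orbit. It is elementary that $\cG\le\cHZ$, since a large ball carries a large Hamiltonian without fast orbits. Our main result is a converse: a large Hamiltonian without fast orbits produces a large ball.

\begin{theorem}\label{thm:main}
If $M$ is an exact symplectic manifold, then
\[
\cHZ(M)\le\cst(M).
\]
Consequently $\lim_{N\to\infty}\cHZ(M\times\C^N)=\lim_{N\to\infty}\cG(M\times\C^N)$.
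\end{theorem}

No condition at infinity is imposed on $M$. Exactness cannot be dropped, see Remark \ref{rmk:exact}. Our second result says that the bound is sharp for convex bodies, and that little room is needed in the new directions. Let $P^N(A)=B^2(A)^N\subset\C^N$. If $0\in\operatorname{int}K$, let $\|x\|_K=\inf\{r>0\mid x\in rK\}$.

\begin{theorem}\label{thm:convex}
Every convex body $K\subset\R^{2n}$ satisfies
\[
\cst(K)=\cEHZ(K).
\]
Moreover, suppose that $0\in\operatorname{int}K$ and $0<a<A=\cEHZ(K)$. Then for all sufficiently large $N$,
\begin{equation}\label{eq:target}
B^{2n+2N}(a)\hookrightarrow\Big\{(x,w)\in K\times P^N(A)\;\Big|\;\|x\|_K^2+\frac{\pi|w|^2}{2A}\le1\Big\}.
\end{equation}
\end{theorem}

Thus the minimal action has a description in which no dynamics appears. It is the supremum of the capacities of the symplectic balls, of any dimension, whose projection to $\C^n$ lies in $K$. Our third result answers Question \ref{q:main}. Its first part is the stable form of the strong Viterbo conjecture.

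\begin{theorem}\label{thm:axiom}
\begin{enumerate}
\item[(a)] If $c$ is a stable ball normalized capacity, then $c(K)=\cEHZ(K)$ for every convex body $K\subset\R^{2n}$ and every $n$.
\item[(b)] The function $\cEHZ$ is the only function $c$ on convex bodies of all even dimensions which is monotone under symplectic embeddings and satisfies
\[
c(B^{2n}(a))=a,\qquad c(K\times K')=\min\{c(K),c(K')\}.
\]
\end{enumerate}
\end{theorem}

The lower bound on $c$ in Theorem \ref{thm:axiom} is the inequality which fails without stability, and it comes from Theorem \ref{thm:convex}. The upper bound is a separate matter of embedding $K$ into a cylinder. For $n=2$ that embedding is due to Abbondandolo, Edtmair and Kang \cite{AEK}. We need it for all $n$, so we include a proof in Section \ref{sec:axiom}. Theorems \ref{thm:main} and \ref{thm:convex} do not depend on that section.

\begin{rmk}
Hofer and Zehnder proved by a variational argument that $\cHZ(\operatorname{int}Z^{2n}(1))\le1$. This inequality implies the non-squeezing theorem, as well as Viterbo's theorem \cite{Vit} that every closed hypersurface of contact type in $\R^{2n}$ has a closed characteristic, see \cite{HZ}. Theorem \ref{thm:main} reverses the first implication, since non-squeezing in all dimensions gives $\cHZ(\operatorname{int}Z^{2n}(1))\le\cst(Z^{2n}(1))=1$. The proof of Theorem \ref{thm:main} uses neither holomorphic curves nor the action functional.
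\end{rmk}

It has been known since the work of Guth \cite{Guth} that stabilization can increase the Gromov width: the product of a punctured torus with $\C$ contains arbitrarily large balls. Abbondandolo and Matveyev \cite{AM} used Guth's constructions to produce symplectic balls whose projections to $\C^2$ have arbitrarily small volume. A different source of large balls is a Hamiltonian circle action, as in \cite{KT}. Theorem \ref{thm:main} requires neither special topology nor symmetry.

The closest precursor of our argument is an observation recorded in the introduction of \cite{HO}. If a ball in $K$ shares no closed characteristic with $\partial K$, then it can be pushed off the boundary and enlarged. This principle goes back to Sullivan \cite{Sul} and to Laudenbach and Sikorav \cite{LS}. It gives no control on the size of the gain, and by Theorem \ref{thm:HO} its iteration can stall. We obtain a uniform gain by using new coordinates at each step. We couple the Hamiltonian weakly to harmonic oscillators of period $1$, as in the repeated interaction models of dissipation in physics \cite{AP}. To second order, the coupling lowers the energy when the flow has frequencies strictly between $0$ and $2\pi$. We show that such frequencies are always available when there are no fast orbits. The gain is then spent on expanding the ball by the Liouville flow.

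The paper has four more sections. In Section \ref{sec:flows} we prove a lemma about flows without fast orbits. In Section \ref{sec:balls} we construct the balls and prove Theorem \ref{thm:main}. Section \ref{sec:convex} contains the proof of Theorem \ref{thm:convex} and two of its consequences, and Section \ref{sec:axiom} contains the proof of Theorem \ref{thm:axiom}.

\section{Flows without fast orbits}\label{sec:flows}

This section involves no symplectic geometry. Let $\varphi^t$ be a complete smooth flow on a manifold $O$. A dot over a function denotes its derivative along the flow, and $u\cdot v$ denotes the real Euclidean inner product on $\C^m$. We fix $\theta\in[0,1/2)$. For a smooth map $L:O\to\C^m$, we define
\begin{equation}\label{eq:D}
D_L=\frac{(\dot L-2\pi i\theta L)\cdot(\dot L-2\pi iL)}{4\pi(1-\theta)}.
\end{equation}
At a point where $\dot L=i\nu L$ with $\nu\in\R$, we have
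\begin{equation}\label{eq:freq}
D_L=\frac{(\nu-2\pi\theta)(\nu-2\pi)}{4\pi(1-\theta)}\,|L|^2.
\end{equation}
This is negative if $L\ne0$ and $2\pi\theta<\nu<2\pi$. The case $\theta=0$ suffices for Theorem \ref{thm:main}. Positive values of $\theta$ give the bound on $|w|$ in \eqref{eq:target}.

The proof of the next lemma combines the Hahn--Banach argument of Sullivan \cite{Sul} with the description of a flow by its return times to a section, which goes back to Ambrose and Kakutani \cite{AK}.

\begin{lem}\label{lem:dyn}
Let $\Sigma\subset O$ be a non-empty compact invariant set which contains no fast orbit. Let $f:\Sigma\to\R$ be a continuous function which is negative at every fixed point of the flow in $\Sigma$. Then there exist $m\ge1$, $L\in C_c^\infty(O,\C^m)$ and $g\in C_c^\infty(O,\R)$ such that
\[
f+\dot g+D_L<0\quad\text{on }\Sigma.
\]
\end{lem}

\begin{proof}
Let $\mathcal D\subset C(\Sigma)$ be the set of all functions $\dot g+D_L$, with $m$ arbitrary. It is a convex cone containing $0$, because $D_{(L,L')}=D_L+D_{L'}$ and $D_{sL}=s^2D_L$ for $s\in\R$. Suppose that the lemma is false. Then the convex set $f+\mathcal D$ is disjoint from the open convex cone of negative functions. By the Hahn--Banach and Riesz theorems, there is a Borel probability measure $\mu$ on $\Sigma$ such that $\int(f+D)\,d\mu\ge0$ for all $D\in\mathcal D$. Since $\mathcal D$ is a cone and contains $\pm\dot g$, we obtain
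\begin{equation}\label{eq:mu}
\int f\,d\mu\ge0,\qquad\int\dot g\,d\mu=0,\qquad\int D_L\,d\mu\ge0
\end{equation}
for all $g$ and $L$. The middle identity, applied to $g\circ\varphi^t$, shows that $\mu$ is invariant. Hence $h\mapsto h\circ\varphi^t$ is a strongly continuous unitary group on $L^2(\mu)$.

We first extend the last inequality in \eqref{eq:mu} to rougher functions. Let $\ell,\ell':\Sigma\to\C$ be bounded Borel functions such that
\begin{equation}\label{eq:ac}
\ell(\varphi^t(x))-\ell(x)=\int_0^t\ell'(\varphi^s(x))\,ds\qquad\text{for all }x\in\Sigma,\ t\in\R.
\end{equation}
We claim that
\begin{equation}\label{eq:rough}
\int(\ell'-2\pi i\theta\ell)\cdot(\ell'-2\pi i\ell)\,d\mu\ge0.
\end{equation}
Let $\mathcal G$ be the closure in $L^2(\mu)\times L^2(\mu)$ of the set of pairs $(L,\dot L)$ with $L\in C_c^\infty(O,\C)$. By \eqref{eq:mu} and continuity, it is enough to show that $(\ell,\ell')\in\mathcal G$. For $t>0$, let $A_th=t^{-1}\int_0^th\circ\varphi^s\,ds$. Choose $L_j\in C_c^\infty(O,\C)$ converging to $\ell$ in $L^2(\mu)$. The function $A_tL_j$ is smooth with compact support, and its derivative along the flow is $(L_j\circ\varphi^t-L_j)/t$. Letting $j\to\infty$ and using \eqref{eq:ac}, we get $(A_t\ell,A_t\ell')\in\mathcal G$. Letting $t\to0$ proves the claim.

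Now suppose that the support of $\mu$ contains a point $x_0$ which is not fixed. Choose a small compact disk $S\subset O$ of codimension one, centered at $x_0$ and transverse to the flow. There is $t_0\in(0,1)$ such that $\varphi^t(S)\cap S=\emptyset$ for $0<t\le t_0$. Since $x_0$ is not on a fast orbit, $\varphi^t(x_0)\ne x_0$ for $t\in[t_0,1]$. After shrinking $S$ we may therefore assume that
\begin{equation}\label{eq:return}
\varphi^t(S)\cap S=\emptyset\qquad\text{for }0<t\le1.
\end{equation}
Let $\Sigma'$ be the set of $x\in\Sigma$ for which $\{t\mid\varphi^t(x)\in S\}$ is unbounded above and below. This is an invariant Borel set. The flow box $\bigcup_{|t|\le t_0}\varphi^t(S)$ is a neighborhood of $x_0$, so it has positive measure. By the Poincar\'e recurrence theorem, $\mu(\Sigma')>0$.

For $x\in\Sigma'$, let $t_-(x)\le0<t_+(x)$ be the consecutive times at which the orbit of $x$ meets $S$. These are Borel functions because $S$ is compact. By \eqref{eq:return}, $\tau=t_+-t_->1$. Let $j\ge1$ be the integer such that $j<\tau\le j+1$, and put $\nu=2\pi j/\tau$. Then
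\[
2\pi\theta<\pi\le\nu<2\pi.
\]
Define $\ell=e^{-i\nu t_-}$ and $\ell'=i\nu\ell$ on $\Sigma'$, and $\ell=\ell'=0$ on $\Sigma\setminus\Sigma'$. Along an orbit in $\Sigma'$, the function $\ell$ equals $1$ at each visit to $S$, and it makes $j$ full turns at the constant speed $\nu$ before the next visit. So \eqref{eq:ac} holds. But the integral in \eqref{eq:rough} equals
\[
\int_{\Sigma'}(\nu-2\pi\theta)(\nu-2\pi)\,d\mu<0,
\]
which is a contradiction.

Therefore $\mu$ is supported on fixed points. It follows that $\int f\,d\mu<0$, and this contradicts \eqref{eq:mu}.
\end{proof}

\section{Balls in stabilized manifolds}\label{sec:balls}

In this section we prove Theorem \ref{thm:main} in the following more precise form. We define Hamiltonian vector fields by $dH=\omega(\,\cdot\,,X_H)$, and we write $Q(w)=\pi|w|^2$ in every dimension. The flow of $Q$ is then $w\mapsto e^{2\pi it}w$.

\begin{theorem}\label{thm:precise}
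Let $M$ be an exact symplectic manifold of dimension $2n$, and let $U:M\to[0,\infty)$ be a smooth function which vanishes on a non-empty open set. Suppose that $\{U\le T\}$ is compact and contains no fast orbit of $X_U$. Let $\theta\in[0,1/2)$, and let $a,\epsilon>0$ satisfy $a+\epsilon<T$. Then for all sufficiently large $N$ there is a symplectic embedding
\[
\Psi=(x,w):B^{2n+2N}(a)\hookrightarrow M\times P^N(a+\epsilon)
\]
such that
\begin{equation}\label{eq:energy}
U(x(z))+\theta Q(w(z))\le Q(z)+\epsilon\qquad\text{for all }z\in B^{2n+2N}(a).
\end{equation}
\end{theorem}

The embedding is obtained by iterating a single map, which we construct first. We keep the hypotheses of Theorem \ref{thm:precise}.

\begin{lem}\label{lem:step}
Let $0<\delta<T$ and $V=U+\delta$. There exist $m\ge1$ and $C_0>0$ with the following property. For all sufficiently small $\eta>0$, and with $\kappa=e^{\eta^2}$, there is an embedding $\Phi:(x,w)\mapsto(x',w')$ of a neighborhood of
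\[
W=\{(x,w)\in M\times\C^m\mid V(x)+Q(w)\le T\}
\]
into $M\times\C^m$ such that $\Phi^*\omega=\kappa\omega$ and, on $W$,
\begin{align}
V(x')+\theta Q(w')&\le\kappa\big(V(x)+Q(w)\big),\label{eq:step1}\\
|w'-\sqrt\kappa\,w|&\le C_0\eta.\label{eq:step2}
\end{align}
\end{lem}

\begin{proof}
Since $M$ is exact, it has a vector field $Y_0$ with $\mathcal L_{Y_0}\omega=\omega$. The flow of $X_V=X_U$ is complete on $O=\{U<T\}$, and $\Sigma=\{V\le T\}$ is a compact invariant subset of $O$. The function $f=dV(Y_0)-V$ equals $-V\le-\delta$ at the critical points of $V$. Let $m$, $L$ and $g$ be given by Lemma \ref{lem:dyn}, and extend $L$ and $g$ by zero to $M$. Every real function $h$ on $M$ satisfies
\begin{equation}\label{eq:bracket}
dV(X_h)=-dh(X_V)=-\dot h.
\end{equation}
So the vector field $Y=Y_0-X_g$ satisfies $\mathcal L_Y\omega=\omega$ and, for some $\gamma>0$,
\begin{equation}\label{eq:gap}
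dV(Y)+D_L\le V-\gamma\qquad\text{on }\Sigma.
\end{equation}

On $M\times\C^m$, let $\phi^t$ be the Hamiltonian flow of
\[
\chi(x,w)=w\cdot L(x),
\]
and let $\psi^t$ be the flow of the Liouville vector field $(Y,w/2)$. We set
\[
\Phi=\psi^{\eta^2}\circ\phi^\eta.
\]
For small $\eta$ this is an embedding of a neighborhood of the compact set $W$, and $\Phi^*\omega=\kappa\omega$. If $w_j=u_j+iv_j$, then
\[
X_\chi=\Big(\sum_{j=1}^m\big(u_jX_{\operatorname{Re}L_j}+v_jX_{\operatorname{Im}L_j}\big),\ iL\Big).
\]
The second component is bounded, which gives \eqref{eq:step2}.

To prove \eqref{eq:step1}, let $E(x,w)=V(x)+\theta Q(w)$ and $R=\dot L-2\pi i\theta L$. By \eqref{eq:bracket},
\[
X_\chi E=-w\cdot\dot L+2\pi\theta\,w\cdot iL=-w\cdot R.
\]
The first component of $X_\chi$ is linear in $w$. So, uniformly on $W$,
\[
X_\chi X_\chi E=-iL\cdot R+O(|w|^2).
\]
The derivative of $E$ along $(Y,w/2)$ is $dV(Y)+\theta Q$. By Taylor's formula in $\eta$, there is a constant $C$ such that on $W$, for all small $\eta$,
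\begin{equation}\label{eq:taylor}
E\circ\Phi\le V+\theta Q-\eta\,w\cdot R+\eta^2\Big(dV(Y)-\frac12\,iL\cdot R\Big)+C\eta^2|w|^2+C\eta^3.
\end{equation}
For small $\eta$ the number $b=\pi(1-\theta)-C\eta^2$ is positive, and
\begin{equation}\label{eq:square}
-\eta\,w\cdot R\le b|w|^2+\frac{\eta^2|R|^2}{4b}=(1-\theta)Q-C\eta^2|w|^2+\frac{\eta^2|R|^2}{4\pi(1-\theta)}+O(\eta^4).
\end{equation}
Since $\dot L-2\pi iL=R-2\pi(1-\theta)iL$, the definition \eqref{eq:D} reads
\[
D_L=\frac{|R|^2}{4\pi(1-\theta)}-\frac12\,iL\cdot R.
\]
Combining \eqref{eq:taylor}, \eqref{eq:square} and \eqref{eq:gap}, we obtain
\[
E\circ\Phi\le V+Q+\eta^2\big(dV(Y)+D_L\big)+O(\eta^3)\le(1+\eta^2)V+Q-\gamma\eta^2+O(\eta^3)
\]
uniformly on $W$. For small $\eta$ the right-hand side is at most $\kappa(V+Q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:precise}]
It is enough to find one value of $N$. Indeed, the product of $\Psi$ with the identity of $\C$, restricted to $B^{2n+2N+2}(a)$, has the same properties.

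By Darboux's theorem there are $r\in(0,a)$ and a symplectic embedding $\iota:B^{2n}(r)\hookrightarrow\{U=0\}$. We apply Lemma \ref{lem:step} with $\delta=\epsilon r/(2a)$. We then choose $\eta$ so small that the conclusion of the lemma holds, that $\kappa\le2$, and that
\begin{equation}\label{eq:eta}
\sqrt{a/\pi}+C_0\eta\sqrt{2a/r}\le\sqrt{(a+\epsilon)/\pi}.
\end{equation}
Let $k\ge1$ be the least integer such that $\kappa^kr\ge a$. Then
\begin{equation}\label{eq:k}
\kappa^k\le2a/r,\qquad\kappa^k\delta\le\epsilon.
\end{equation}

Put $N=km$, and write the points of $M\times\C^N$ as $(x,w_1,\dots,w_k)$ with $w_j\in\C^m$. For $1\le j\le k$, let $\Phi_j$ be the map which applies $\Phi$ to $(x,w_j)$ and multiplies every other block by $\sqrt\kappa$. It is an embedding of its domain, and $\Phi_j^*\omega=\kappa\omega$. For $0\le j\le k$, let
\[
E_j=V(x)+\theta\sum_{l\le j}Q(w_l)+\sum_{l>j}Q(w_l).
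\]
If $E_{j-1}\le T$, then $(x,w_j)\in W$. So $\Phi_j$ is defined near $\{E_{j-1}\le T\}$, and \eqref{eq:step1} gives
\begin{equation}\label{eq:induct}
E_j\circ\Phi_j\le\kappa E_{j-1}\qquad\text{on }\{E_{j-1}\le T\}.
\end{equation}

For $z=(z_0,z_1,\dots,z_k)\in B^{2n+2N}(a)$, with $z_0\in\C^n$ and $z_j\in\C^m$, let
\[
\Phi_0(z)=\big(\iota(\kappa^{-k/2}z_0),\ \kappa^{-k/2}z_1,\dots,\kappa^{-k/2}z_k\big).
\]
This is well defined because $\kappa^{-k}a\le r$. We have $\Phi_0^*\omega=\kappa^{-k}\omega$ and $E_0\circ\Phi_0=\delta+\kappa^{-k}Q$. It follows by induction from \eqref{eq:induct} and \eqref{eq:k} that for each $j\le k$ the map $\Phi_j\circ\dots\circ\Phi_0$ is defined near the ball, and that on the ball
\[
E_j\circ\Phi_j\circ\dots\circ\Phi_0\le\kappa^j(\delta+\kappa^{-k}Q)\le\epsilon+Q<T.
\]
Let $\Psi=\Phi_k\circ\dots\circ\Phi_0$. The conformal factors cancel, so $\Psi$ is a symplectic embedding. The case $j=k$ of the last inequality implies \eqref{eq:energy}.

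Finally, each of the maps $\Phi_1,\dots,\Phi_k$ multiplies the $j$-th block by $\sqrt\kappa$, except for the single error \eqref{eq:step2} made by $\Phi_j$. Hence $|w_j(z)-z_j|\le C_0\eta\,\kappa^{k/2}$. By \eqref{eq:eta} and \eqref{eq:k}, we conclude that $w(z)\in P^N(a+\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $0<a<\cHZ(M)$. Choose $H$ as in the definition of $\cHZ$ with $\max H>a$, and choose $T\in(a,\max H)$. The function $U=\max H-H$ satisfies the hypotheses of Theorem \ref{thm:precise}. So $\cst(M)\ge a$, which proves the first statement. Applying it to the exact manifold $M\times\C^N$, we get
\[
\cG(M\times\C^N)\le\cHZ(M\times\C^N)\le\cst(M\times\C^N)=\cst(M).
\]
The second statement follows by letting $N\to\infty$.
\end{proof}

\begin{rmk}\label{rmk:exact}
Theorem \ref{thm:main} fails for $M=S^2\times S^2$ with both factors of area $1$. The sum of the two height functions, slightly slowed down and flattened near the poles, shows that $\cHZ(M)\ge2$. On the other hand, for every compatible almost complex structure on $M\times T^{2N}$ there is a holomorphic sphere of area $1$ through each point. So $\cst(M)\le1$ by the argument of \cite{gromov}.
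\end{rmk}

\section{The stable Gromov width of convex bodies}\label{sec:convex}

We now prove Theorem \ref{thm:convex}. We use two known properties of $\cEHZ$. It agrees with the Hofer--Zehnder capacity of the interior \cite{HZ90,HZ}, so it is monotone under symplectic embeddings. It also satisfies the product formula
\begin{equation}\label{eq:product}
\cEHZ(K\times K')=\min\{\cEHZ(K),\cEHZ(K')\}
\end{equation}
for convex bodies, see \cite[Proposition 1.5]{HOp}.

If $B^{2n+2N}(a)\hookrightarrow K\times\C^N$, then by compactness the image lies in $K\times B^{2N}(R)$ for some $R$. So $a\le\cEHZ(K)$ by \eqref{eq:product}, and hence $\cst(K)\le\cEHZ(K)$. The reverse inequality follows from \eqref{eq:target} after a translation.

To prove \eqref{eq:target}, we may assume that $K$ is smooth. Indeed, $K$ contains a smooth convex body $K'$ with $0\in\operatorname{int}K'$ and $\cEHZ(K')>a$, and the target in \eqref{eq:target} for $K'$ is contained in the one for $K$. Let $H(x)=\|x\|_K^2$. On every positive level of $H$, the flow of $X_H$ is conjugate to the Reeb flow of $\partial K$, so all its periods are at least $A$. Choose $\epsilon\in(0,1)$ such that
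\[
\frac{a+\epsilon}{1-\epsilon}+\epsilon<A.
\]
Let $\rho:[0,\infty)\to[0,\infty)$ be a smooth function which vanishes near $0$ and satisfies
\[
0\le\rho'\le1-\epsilon,\qquad\rho(s)\ge(1-\epsilon)(s-\epsilon).
\]
Then $U=\rho(AH)$ is smooth and proper on $\R^{2n}$, and it vanishes near the origin. Since $X_U=A\rho'(AH)X_H$, its non-constant periodic orbits have period at least $1/(1-\epsilon)>1$. We apply Theorem \ref{thm:precise} with $T=A$ and $\theta=(1-\epsilon)/2$. Every point $(x,w)$ in the image of $\Psi$ satisfies $w\in P^N(A)$ and
\[
(1-\epsilon)\Big(AH(x)-\epsilon+\frac{Q(w)}2\Big)\le U(x)+\theta Q(w)\le a+\epsilon.
\]
Thus $AH(x)+Q(w)/2<A$. This proves \eqref{eq:target} and Theorem \ref{thm:convex}.\qed

\medskip

For the body of Theorem \ref{thm:HO}, we obtain two consequences.

\begin{cor}
\begin{enumerate}
\item[(a)] There are convex bodies $K$ and $K'$ such that $\cG(K\times K')>\cG(K)$. So the Gromov width does not satisfy the product formula on convex bodies.
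\item[(b)] For large $N$ there is a symplectic embedding of $B^{4+2N}(1)$ into $\C^2\times\C^N$ whose projection to $\C^2$ has a convex hull of smaller volume than $B^4(1)$.
\end{enumerate}
\end{cor}

\begin{proof}
Choose $a<1$ such that $\operatorname{vol}(K_0)<a^2/2$. Then $\cG(K_0)<a$, while $B^{4+2N}(a)\hookrightarrow K_0\times P^N(1)$ for large $N$. This gives (a), and rescaling by $a^{-1/2}$ gives (b).
\end{proof}

\begin{rmk}
Convexity was not used in the construction of the embedding for smooth $K$. The same choice of $U$ shows that if a Liouville domain $X$ has no closed Reeb orbit of period less than $A$, then $\cst(X)\ge A$. For example, the stable Gromov width of the unit cotangent disk bundle of a closed Riemannian manifold is at least the length of the shortest closed geodesic. Similarly, the examples of \cite{ABHS} give star-shaped domains in $\R^4$ of arbitrarily small volume with $\cst\ge1$.
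\end{rmk}

\begin{rmk}
The number $N$ in Theorem \ref{thm:convex} depends on $K$ and $a$, and our proof gives no explicit bound for it. We do not know whether $\cG(K\times\C^N)=\cEHZ(K)$ holds for some $N$ depending only on $n$.
\end{rmk}

\section{Proof of Theorem \ref{thm:axiom}}\label{sec:axiom}

It remains to bound a capacity from above. Throughout this section $K\subset\R^{2n}$ is a convex body and $a>\cEHZ(K)$. We first enclose $K$ in a polyhedron of a special form. The functional in the proof is that of Clarke's dual action principle \cite{Cla}. The idea of reordering the edges of a polygon comes from the work of Haim-Kislev \cite{HK}, whose results on hyperplane cuts also suggested the functions $g_k$.

\begin{lem}\label{lem:polygon}
There exist $m\ge1$, vectors $z_0,\dots,z_m\in\R^{2n}$ and affine functions $g_0,\dots,g_m$ with $dg_j=\omega(z_j,\,\cdot\,)$ such that, with $b_k=\omega(z_{k-1},z_k)$:
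\begin{enumerate}
\item[(i)] $\omega(z_j,z_k)>0$ for all $j<k$;
\item[(ii)] $b_1+\dots+b_m<2a$;
\item[(iii)] on $K$ we have $g_0\ge0$, $g_m\le0$, and $g_{k-1}-g_k\le b_k$ for $1\le k\le m$.
\end{enumerate}
\end{lem}

\begin{proof}
After enlarging $K$ slightly, we may assume that it is smooth. Let $\sigma(v)=\max_{x\in K}\omega(x,v)$. For a sequence of vectors $e=(e_0,\dots,e_{m+1})$ with sum zero, put
\[
\Lambda(e)=\sum_i\sigma(e_i),\qquad\mathcal A(e)=\frac12\sum_{i<j}\omega(e_i,e_j).
\]
So $\mathcal A(e)$ is the symplectic area of the closed polygon with edges $e_i$. Let $\gamma$ be a closed characteristic of $\partial K$ of minimal action. Its velocity is a positive multiple of $i\nu$, where $\nu$ is the outer normal, and $\omega(x,i\nu)=x\cdot\nu$. Hence $\sigma(\gamma')=\omega(\gamma,\gamma')$. For polygons inscribed in $\gamma$ with mesh tending to zero, it follows that $\Lambda\to2\cEHZ(K)$ and $\mathcal A\to\cEHZ(K)$. So there is $e$ with $m\ge1$ and
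\begin{equation}\label{eq:iso}
\Lambda(e)>0,\qquad\Lambda(e)^2<4a\,\mathcal A(e).
\end{equation}

Let $I$ and $J$ be disjoint non-empty sets of indices whose union omits some index. Then $\omega(\sum_{i\in I}e_i,\sum_{j\in J}e_j)$ is a non-zero polynomial on the space of sequences with sum zero. After a small perturbation of $e$, none of these polynomials vanishes at $e$. Next we reorder the $e_i$ so as to maximize $\mathcal A$, which does not change $\Lambda$. Finally we rescale $e$ so that $\Lambda=2\mathcal A$. These operations preserve \eqref{eq:iso}, and so $\mathcal A<a$.

Let $z_k=e_0+\dots+e_k$. For $j<k\le m$, exchanging the blocks $(e_0,\dots,e_j)$ and $(e_{j+1},\dots,e_k)$ changes $\mathcal A$ by $-\omega(z_j,z_k-z_j)=-\omega(z_j,z_k)\ne0$. So maximality gives (i). We have $b_1+\dots+b_m=2\mathcal A$, which gives (ii). Define
\[
g_k(x)=\sum_{i=0}^k\big(\sigma(e_i)-\omega(x,e_i)\big)-\sum_{i=1}^kb_i.
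\]
The $m+2$ functions $\sigma(e_i)-\omega(\,\cdot\,,e_i)$ are non-negative on $K$, and their sum is $\Lambda=b_1+\dots+b_m$. This gives (iii).
\end{proof}

\begin{lem}\label{lem:cylinder}
There is a symplectomorphism of $\R^{2n}$ which maps $K$ into $Z^{2n}(a)$.
\end{lem}

\begin{proof}
We will construct global symplectic coordinates whose first pair $(G,F)$ maps $K$ into a disk of area less than $a$. We use the data of Lemma \ref{lem:polygon}. Let $\beta_0$ and $\beta_1$ be the minimum and the maximum of $\omega(z_j,z_k)$ over $j<k$, and let $C=2\beta_1/\beta_0$. Put $v=z_m-z_0$. By (i), $\alpha=\min_j\omega(z_j,v)$ is positive. Choose linear coordinates $(q,p,\xi)\in\R\times\R\times\R^{2n-2}$ such that $\partial_p=v$ and $\omega=dq\wedge dp+\omega'$, where $\omega'$ is the standard form in $\xi$. Then $q=\omega(\,\cdot\,,v)$.

Fix $\epsilon>0$ and let $\delta=\epsilon/m$. Let $\rho_0\equiv1$. For $1\le k\le m$, choose a smooth function $\rho_k:\R\to[0,1]$ which equals $0$ on $(-\infty,k-1]$, equals $1$ on $[k,\infty)$, and has positive derivative in between. Define
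\[
S_t=-\epsilon\log\sum_{j=0}^m\rho_j(t)e^{-g_j/\epsilon},\qquad
\mu_j=\rho_j(t)e^{(S_t-g_j)/\epsilon},\qquad
\zeta_t=\sum_{j=0}^m\mu_jz_j.
\]
The $\mu_j$ are non-negative with sum $1$, and $dS_t=\omega(\zeta_t,\,\cdot\,)$. For fixed $x$, the function $t\mapsto S_t(x)$ is bounded and non-increasing. So the equation $S_t(x)=\delta t$ has a unique solution $t=F(x)$. The function $F$ is smooth, and
\[
dF=\omega(\widehat\zeta,\,\cdot\,),\qquad\text{where }\ \widehat\zeta=\frac{\zeta_t}{\delta-\partial_tS_t}\bigg|_{t=F}.
\]
On $K$ we have $S_0=g_0\ge0$ and $S_m\le g_m\le0$. Hence $0\le F\le m$ on $K$.

The vector fields $\zeta_t$ and $\widehat\zeta$ are bounded, hence complete. They are tangent to $\{F=t\}=\{S_t=\delta t\}$ and have the same orbits there. We have
\[
dq(\zeta_t)=dS_t(\partial_p)=\omega(\zeta_t,v)\ge\alpha.
\]
It follows that every orbit of $\widehat\zeta$ crosses the hyperplane $\Pi=\{q=\min_Kq\}$ exactly once and transversally. It also follows that $(F,\xi):\Pi\to\R\times\R^{2n-2}$ is a diffeomorphism. The flow of $\widehat\zeta$ therefore identifies $\R\times\Pi$ with $\R^{2n}$. Let $G$ be the time coordinate, and let $\widehat\xi$ be the extension of $\xi|_\Pi$ which is constant along the orbits. The flow preserves $\omega$ and $F$, and $\omega|_\Pi=\omega'$. So $(G,F,\widehat\xi)$ is a symplectomorphism of $\R^{2n}$ onto $\R^2\times\R^{2n-2}$. By the choice of $\Pi$, we have $G\ge0$ on $K$.

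We now bound $G$ from above on $K$. Let $x\in K$ with $t=F(x)\in(k-1,k)$, and put $s=s(t)=-\epsilon\log\rho_k(t)$. Then $\mu_j=0$ for $j>k$, and $-\partial_tS_t=|s'(t)|\mu_k$. The trajectory of $\zeta_t$ from $\Pi$ to $x$ takes a time $\tau\le\tau_0:=(\max_Kq-\min_Kq)/\alpha$. Integrating along it, we have
\begin{equation}\label{eq:G}
G(x)=\delta\tau+|s'(t)|\int_0^\tau\mu_k\,du.
\end{equation}
On this trajectory $S_t$ is constant, and $g_{k-1}\ge S_t=\delta t\ge0$ because $\rho_{k-1}(t)=1$. Moreover, by (i),
\begin{align*}
\frac{d\mu_k}{du}&=\frac{\mu_k}{\epsilon}\sum_{j<k}\mu_j\,\omega(z_j,z_k)\ge\frac{\beta_0}{\epsilon}\,\mu_k(1-\mu_k),\\
\frac{dg_{k-1}}{du}&=b_k\mu_k-\sum_{j<k-1}\mu_j\,\omega(z_j,z_{k-1})\ge b_k-2\beta_1(1-\mu_k).
\end{align*}
So the function $\mu_k(g_{k-1}+C\epsilon)$ is non-negative along the trajectory, and its derivative is at least $b_k\mu_k$. Therefore
\begin{equation}\label{eq:lyap}
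b_k\int_0^\tau\mu_k\,du\le\mu_k(x)\big(g_{k-1}(x)+C\epsilon\big).
\end{equation}

Let $r=b_k+\epsilon-s$. Using (iii) and $\delta t\le\epsilon$, we find that at $x$,
\[
\mu_k=e^{(\delta t-g_k-s)/\epsilon}\le e^{(r-g_{k-1})/\epsilon}.
\]
Thus $g_{k-1}\le r+\epsilon\log(1/\mu_k)$ and $\mu_k\le\min\{1,e^{r/\epsilon}\}$. For $0<y\le1$, both $y$ and $y\log(1/y)$ are at most $\sqrt y$. So the right-hand side of \eqref{eq:lyap} is at most
\[
h(r)=\max\{r,0\}+(C+1)\,\epsilon\min\{1,e^{r/(2\epsilon)}\}.
\]

Let $\Gamma(t)$ be the maximum of $G$ on $K\cap\{F=t\}$, with $\Gamma(t)=0$ if this set is empty. As $t$ runs through $(k-1,k)$, the number $r$ increases from $-\infty$ to $b_k+\epsilon$, and $dr=|s'(t)|\,dt$. By \eqref{eq:G} and \eqref{eq:lyap},
\[
\int_0^m\Gamma(t)\,dt\le\epsilon\tau_0+\sum_{k=1}^m\frac1{b_k}\int_{-\infty}^{b_k+\epsilon}h(r)\,dr=\frac12\sum_{k=1}^mb_k+O(\epsilon).
\]
By (ii), this is less than $a$ for small $\epsilon$. The function $\Gamma$ is bounded and upper semicontinuous, so it has a smooth positive majorant on $[0,m]$ with integral less than $a$. Hence $(G,F)(K)$ lies in a smoothly bounded closed disk of area less than $a$. An area-preserving diffeomorphism of the plane takes this disk into $B^2(a)$, which finishes the proof.
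\end{proof}

We can now prove Theorem \ref{thm:axiom}. Let $c$ be a stable ball normalized capacity. By \eqref{eq:smallest} and Theorem \ref{thm:convex},
\[
c(K)\ge\cst(K)=\cEHZ(K).
\]
By Lemma \ref{lem:cylinder}, $c(K)\le c(Z^{2n}(a))=a$ for every $a>\cEHZ(K)$. This proves (a).

We recalled in Section \ref{sec:convex} that $\cEHZ$ has the properties listed in (b). Conversely, let $c$ have these properties, and let $0<a'<A=\cEHZ(K)<a$. For large $N$, Theorem \ref{thm:convex} gives
\[
a'=c\big(B^{2n+2N}(a')\big)\le c\big(K\times P^N(A)\big)\le c(K).
\]
For large $R$, Lemma \ref{lem:cylinder} gives $K\hookrightarrow B^2(a)\times B^{2n-2}(R)$, where the second factor is absent if $n=1$. So $c(K)\le a$. Letting $a'$ and $a$ tend to $A$, we conclude that $c(K)=\cEHZ(K)$.\qed

\end{document}
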